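\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{indentfirst}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\H{\mathbb{H}}
\def\Nil{{\rm Nil}_3}
\def\Ek{\mathbb{E}^3(\kappa,\tau)}
\def\Mk{\mathcal{M}^2(\kappa)}
\def\cE{\mathcal{E}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diver}{div}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{teo}{Theorem}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\numberwithin{equation}{section}

\begin{document}

\begin{center}
\rule{14cm}{1.5pt}\vspace{0.5cm}

{\Large \bf Stable minimal surfaces and}\\[0.3cm]
{\Large \bf the Bernstein problem in Heisenberg space}\\
\vspace{0.3cm}\rule{14cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{abstract}
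We prove that a complete two-sided stable minimal surface in the Riemannian Heisenberg group $\Nil$ whose intrinsic area growth is at most quartic is a vertical plane or an entire vertical graph. This extends the classification of entire minimal graphs by holomorphic quadratic differentials to all area-minimizing surfaces, and it solves the horizontal Bernstein problem in $\Nil$. The proof rests on a subsolution of the Jacobi equation built from the Abresch-Rosenberg differential.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Bernstein problem in the Heisenberg space $\Nil$ was solved by Fern\'andez and Mira \cite{FeMi2}. They proved that each holomorphic quadratic differential on $\C$ or $\D$, other than the zero differential on $\C$, is the Abresch-Rosenberg differential of a $2$-parameter family of (generically non-congruent) entire minimal vertical graphs, and that these families contain all such graphs.

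In $\R^3$, Bernstein's theorem remains true when the hypothesis of being a graph is replaced by a variational one, such as minimizing area or being stable. The aim of this paper is to carry out this step in $\Nil$, for all area-minimizing surfaces and for a wide class of stable ones.

We use the model of $\Nil$ given by $\R^3$ with the left-invariant metric
$$dx_1^2+dx_2^2+\Big(dx_3+\frac12(x_2\,dx_1-x_1\,dx_2)\Big)^2 .$$
The map $\pi(x_1,x_2,x_3)=(x_1,x_2)$ is a Riemannian submersion onto $\R^2$. A \emph{vertical plane} is the preimage of a straight line, and an \emph{entire vertical graph} is a surface on which $\pi$ is a diffeomorphism onto $\R^2$.

Surfaces will be connected and without boundary. A two-sided minimal surface is \emph{stable} if the second variation of area is nonnegative for all compactly supported variations. It is \emph{area-minimizing} if it is properly embedded and bounds a region that minimizes perimeter in every bounded open set. Finally, a complete surface has \emph{at most quartic area growth} if its intrinsic balls $B_R$ centered at some point satisfy
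\begin{equation}\label{growth}
\Area(B_R)\leq C R^4 \qquad \text{for all } R\geq 1
\end{equation}
and some constant $C$. The exponent $4$ is that of the volume growth of $\Nil$. Hence \eqref{growth} holds, for instance, if the area of the surface inside ambient unit balls, counted with multiplicity, is uniformly bounded.

It is conjectured that every complete two-sided stable minimal surface in $\Nil$ is a vertical plane or an entire vertical graph (see \cite{DMR2}). Daniel and Hauswirth \cite{DaHa} proved this for surfaces transverse to the fibers of $\pi$. Without transversality, the known results require the surface to be small at infinity. Manzano, P\'erez and Rodr\'{\i}guez \cite{MPR} proved the conjecture for parabolic surfaces, and so for those of quadratic area growth. Espinar \cite{Esp} and Manzano and Nelli \cite{MaNe} dealt with surfaces whose angle function is square integrable. Recently, Manzano \cite{Man2} showed that quadratic area growth forces the surface to be a vertical plane.

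None of these smallness conditions holds for all entire minimal graphs. Those modelled on $\D$ are not parabolic, and no entire minimal graph has quadratic area growth \cite{Man2} or square integrable angle function \cite{MaNe}. Our main result gives conditions that are both necessary and sufficient.

\begin{teo}[Main Theorem]\label{th:main}
Let $\Sigma$ be a complete two-sided minimal surface immersed in $\Nil$. The following are equivalent:
\begin{enumerate}[\rm (i)]
\item $\Sigma$ is stable and has at most quartic area growth.
\item $\Sigma$ is area-minimizing.
\item $\Sigma$ is a vertical plane or an entire vertical graph.
\end{enumerate}
Thus, apart from vertical planes, the surfaces in {\rm (i)} and {\rm (ii)} are exactly the members of the $2$-parameter families associated in {\rm \cite{FeMi2}} to the holomorphic quadratic differentials on $\C$ (not identically zero) and on $\D$.
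\end{teo}

The new implication is (i) $\Rightarrow$ (iii); the implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) are elementary. Observe that (i) assumes nothing about embeddedness, properness, topology or conformal type. On the other hand, we have not been able to remove \eqref{growth}, so the conjecture in its full generality remains open. For comparison, in the sub-Riemannian Heisenberg group the complete oriented stable surfaces of class $C^2$ were classified by Hurtado, Ritor\'e and Rosales \cite{HRR}, by methods that rely on the ruling of such surfaces.

Theorem \ref{th:main} has two further consequences. One is the solution of the \emph{horizontal} Bernstein problem, which was posed in \cite{MPR} and studied there for parabolic surfaces: the entire minimal graphs along a horizontal translation form an explicit $3$-parameter family. The other is that two properly embedded minimal surfaces at positive distance from each other are parallel vertical planes. This is a case of the strong half-space conjecture of Daniel, Meeks and Rosenberg \cite{DMR1}, and its proof uses the exponent $4$ in \eqref{growth}.

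The proof has three ingredients. Let $u$ be the angle function, and $q$ the suitably normalized modulus of the Abresch-Rosenberg differential. The first ingredient is an explicit subsolution $v$ of the Jacobi equation, which equals $|u|$ where $q\leq u^2$ and is a strict subsolution elsewhere. Testing stability with a function of the curvature is an idea of Schoen, Simon and Yau \cite{SSY}; the point here is that $v$ must be an exact solution on every entire graph. The second ingredient is a divergence inequality, which shows that $\int_{B_R}v^2$ is smaller than the area by a factor of order $R^{-2}\log R$, up to an error that stability controls. The third is the Liouville argument of Berestycki, Caffarelli and Nirenberg \cite{BCN} (see also \cite{AmCa}), which was applied to $u$ in \cite{MPR}. We need a nonlinear version of it in order to absorb the logarithm and the error.

The paper is structured as follows. In Section \ref{sec:setup} we collect the basic identities and construct $v$. Section \ref{sec:proof} contains the proof of Theorem \ref{th:main}. The argument is intrinsic, so we give it for surfaces of critical mean curvature in all the spaces $\Ek$. In Section \ref{sec:further} we derive the two consequences above and the corresponding theorem for $H=1/2$ surfaces in $\H^2\times\R$.

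\section{Setup: a subsolution of the Jacobi equation}\label{sec:setup}

In this section we fix notation and carry out all the local computations. Background on the material of the first two subsections can be found in \cite{AbRo2,Dan,FeMi1,FeMi2}.

\subsection*{Surfaces of critical mean curvature}

Let $\Ek$, $\kappa\neq4\tau^2$, be the simply connected homogeneous $3$-manifold that fibers over the space form $\Mk$ with bundle curvature $\tau$. We write $\pi$ for the fibration and $\xi$ for the unit vertical Killing field. A surface of constant mean curvature $H$ in $\Ek$ is \emph{critical} if $4H^2+\kappa=0$. In that case $4\tau^2-\kappa=4(H^2+\tau^2)>0$, and we rescale the metric so that
$$\kappa-4\tau^2=-1,\qquad 2(H+i\tau)=e^{i\theta}\quad\text{for some }\theta\in\R .$$
The main examples are minimal surfaces in $\Nil=\mathbb{E}^3(0,1/2)$ and $H=1/2$ surfaces in $\H^2\times\R=\mathbb{E}^3(-1,0)$. There are no compact critical surfaces, as one sees by comparison with the \emph{vertical cylinders} $\pi^{-1}(\Gamma)$, where $\Gamma\subset\Mk$ is a complete curve of geodesic curvature $2H$.

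Let $\Sigma$ be a two-sided critical surface with unit normal $\eta$, induced metric $g$ and Gauss curvature $K$. Its \emph{angle function} is $u=\langle\eta,\xi\rangle$. If $S$ is the shape operator, then
$$K=\det S+\tau^2-u^2,\qquad {\rm Ric}(\eta)=\kappa-2\tau^2+u^2 .$$
So the Jacobi operator $L=\Delta+|S|^2+{\rm Ric}(\eta)$ is
\begin{equation}\label{jacobi}
L=\Delta-2K-u^2 .
\end{equation}
Solutions of $Lw=0$ are called \emph{Jacobi functions}. The normal component of any Killing field is one of them; in particular $Lu=0$. We say that $\Sigma$ is stable if $-\int fLf\geq0$ for all $f\in C_0^\infty(\Sigma)$. By \cite{FiSc}, a complete noncompact surface is stable if and only if it carries a positive Jacobi function.

\subsection*{The Abresch-Rosenberg differential}

Let $z$ be a conformal parameter, and write $g=\lambda|dz|^2$, $p=\langle S\partial_z,\partial_z\rangle$ and $A=\langle\xi,\partial_z\rangle$. The \emph{Abresch-Rosenberg differential}
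$$Q\,dz^2=(e^{i\theta}p+A^2)\,dz^2$$
is holomorphic \cite{AbRo1,AbRo2}. We define a function $q\geq0$ and a real vector field $V$, both global on $\Sigma$, by
$$q=\frac{4|Q|}{\lambda},\qquad \langle V,\partial_z\rangle=e^{-i\theta}A .$$

By Daniel's correspondence \cite{Dan}, each simply connected piece of $\Sigma$ is isometric to a \emph{sister} $H=1/2$ surface in $\H^2\times\R$. The sister has the same angle function, and its data $p,A$ are those of $\Sigma$ multiplied by $e^{-i\theta}$. Therefore it has the same $q$, and $V$ is the gradient of its height function.

Identities of the following type appear in the work of Espinar and Rosenberg \cite{EsRo}. We include the short proof.

\begin{lem}\label{lem:basic}
On any two-sided critical surface we have
\begin{gather}
\diver V=u,\qquad |V|\leq1, \label{divV}\\
|\nabla u|^2=u^2(K+u^2)+\tfrac14(q^2-u^4), \label{gradu}\\
K+u^2\leq\tfrac12(q+u^2),\qquad |\nabla u|\leq\tfrac12(q+u^2), \label{bounds}\\
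\Delta\log q=2K\quad\text{where } q>0. \label{logq}
\end{gather}
\end{lem}

\begin{proof}
The statements are local, so we may assume that $\Sigma$ is an $H=1/2$ surface in $\H^2\times\R$ with height function $h$. Then $V=\nabla h$ and $Q=p+h_z^2$. The structure equations \cite{Dan,FeMi1} give
$$h_{z\bar z}=\frac{\lambda u}{4},\qquad \frac{4|h_z|^2}{\lambda}=1-u^2,\qquad u_z=-\frac{h_z}{2}-\frac{2p}{\lambda}h_{\bar z},\qquad K+u^2=\frac14-\frac{4|p|^2}{\lambda^2}.$$
The first two equations yield \eqref{divV}. Put $\beta=16\lambda^{-2}\Re(Qh_{\bar z}^2)$, so that $|\beta|\leq q(1-u^2)$. Substituting $p=Q-h_z^2$ in the other two, we get
$$u_z=-\frac{u^2}{2}h_z-\frac{2Q}{\lambda}h_{\bar z},\qquad K+u^2=\frac{2u^2-u^4-q^2}{4}+\frac\beta2 .$$
These imply \eqref{bounds}. They also give
$$|\nabla u|^2=\frac{4|u_z|^2}{\lambda}=\frac{(1-u^2)(u^4+q^2)}{4}+\frac{u^2\beta}{2},$$
and eliminating $\beta$ we obtain \eqref{gradu}. Finally, \eqref{logq} holds because $Q$ is holomorphic and $\Delta\log\lambda=-2K$.
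\end{proof}

\subsection*{The subsolution}

On an entire minimal graph in $\Nil$ one has $q\leq u^2$. This is the curvature estimate of Cheng and Yau \cite{ChYa} for the dual spacelike surface in Minkowski space (see \cite{Man1,Man2}). We will not use this fact, but it suggests measuring the failure of $\Sigma$ to be an entire graph by the functions
$$e=\max\{q-u^2,0\},\qquad \omega=\frac{e^3}{q},$$
where $\omega=0$ at the zeros of $q$. Consider the $C^2$ function
$$\Phi(t)=\frac{3+6t^2-t^4}{8}\quad\text{if }|t|\leq1,\qquad\quad \Phi(t)=|t|\quad\text{if }|t|\geq1 .$$

\begin{defi}
We define $v:\Sigma\to[0,\infty)$ by $v=\sqrt q\;\Phi(u/\sqrt q)$ where $q>0$, and by $v=|u|$ where $q=0$.
\end{defi}

Thus $v=|u|$ wherever $q\leq u^2$. Since $3/8\leq\Phi\leq1$ on $[-1,1]$, we have
\begin{equation}\label{vsize}
v^2\leq\max\{u^2,q\}=u^2+e .
\end{equation}
The function $v$ is continuous, and it is of class $C^2$ outside the set
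$$Z=\{q=0\}\cap\{u=0\}.$$
If $u\not\equiv0$, then $Z$ is discrete. This is clear when $Q\not\equiv0$. When $Q\equiv0$, the bound $|\nabla u|\leq u^2/2$ from \eqref{bounds} shows that $u$ has no zeros.

The next lemma is the basis of the paper.

\begin{lem}\label{lem:sub}
On $\Sigma\setminus Z$ we have $v\,Lv\geq\omega/32$.
\end{lem}

\begin{proof}
Near a point with $q=0$ and $u\neq0$ we have $v=|u|$, so $Lv=0=\omega$. We may therefore work where $q>0$. Put
$$\rho=\sqrt q,\qquad t=u/\rho,\qquad \gamma=\nabla\log\rho,\qquad k=K+u^2 .$$
By \eqref{jacobi} and \eqref{logq}, $L\rho=\rho(|\gamma|^2-k)$. The equation $L(\rho t)=Lu=0$ reads $\rho\Delta t+2\langle\nabla\rho,\nabla t\rangle=-tL\rho$. Hence
$$Lv=\rho\,\Phi''(t)|\nabla t|^2+\big(\Phi(t)-t\Phi'(t)\big)L\rho .$$
If $|t|\geq1$, then $Lv=0=\omega$. Assume $|t|<1$ and let $\sigma=1-t^2$. Then $\Phi''=3\sigma/2$ and $\Phi-t\Phi'=3\sigma^2/8$, so
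\begin{equation}\label{Lv}
Lv=\frac38\,\rho\,\sigma\Big(4|\nabla t|^2+\sigma|\gamma|^2-\sigma k\Big).
\end{equation}
Since $\nabla u=\rho(\nabla t+t\gamma)$, identity \eqref{gradu} and the Cauchy-Schwarz inequality give
$$t^2k+\frac{q(1-t^4)}{4}=|\nabla t+t\gamma|^2\leq\frac{1+3t^2}{4\sigma}\,\big(4|\nabla t|^2+\sigma|\gamma|^2\big).$$
Therefore the parenthesis in \eqref{Lv} is at least
$$\sigma\,\frac{4t^2k+q(1-t^4)}{1+3t^2}-\sigma k=\sigma^2\,\frac{q(1+t^2)-k}{1+3t^2}\geq\frac{\sigma^2q\,(1+t^2)}{2(1+3t^2)}\geq\frac{\sigma^2q}{4}.$$
Here we used $k\leq q(1+t^2)/2$, which is the first bound in \eqref{bounds}. Thus $Lv\geq\frac{3}{32}\rho\, q\,\sigma^3$. As $v\geq 3\rho/8$ and $e=q\sigma$, we conclude that
$$vLv\geq\frac{9}{256}\,q^2\sigma^3=\frac{9}{256}\,\omega\geq\frac{\omega}{32}. \qedhere$$
\end{proof}

\section{Solution to the Bernstein problem for stable surfaces of quartic growth}\label{sec:proof}

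In this section we prove Theorem \ref{th:main}. Let $\Sigma$ be a complete two-sided critical surface, and let $B_R$ be its intrinsic balls centered at a fixed point. For $0<R<R'$, the \emph{cutoff between $B_R$ and $B_{R'}$} is the Lipschitz function that equals $1$ on $B_R$, vanishes outside $B_{R'}$, and is affine in the distance function in between.

We begin with an estimate for the size of $v$ that does not use stability.

\begin{lem}\label{lem:L2}
For all $R>0$ and $\delta\geq1/R$,
$$\int_{B_R}v^2\leq36\big(1+\log(1+R)\big)\left(\delta^2\Area(B_{3R})+\delta^{-2}\int_{B_{3R}}\omega\right).$$
\end{lem}

\begin{proof}
Put $\mu=\delta^4+\omega$. We first record some pointwise inequalities. Where $q>2u^2$ we have $e>q/2$, and so $q^2\leq8\omega$. Hence, everywhere on $\Sigma$,
\begin{equation}\label{qomega}
q\leq2u^2+\sqrt{8\omega}.
\end{equation}
By Young's inequality, $\sqrt q\leq\sqrt2\,|u|+(8\omega)^{1/4}\leq2|u|+2\delta^{-3}\mu$. Since $e=(\delta\sqrt q)^{2/3}(\delta^{-2}\omega)^{1/3}$, it follows that
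\begin{equation}\label{ebound}
e\leq\delta\sqrt q+\delta^{-2}\omega\leq2\delta|u|+3\delta^{-2}\mu .
\end{equation}
Next, \eqref{divV} and \eqref{bounds} give $\langle\nabla u,V\rangle\geq-u^2-e/2$. So every nondecreasing $C^1$ function $m$ on $[-1,1]$ satisfies
\begin{equation}\label{divm}
\diver\big(m(u)V\big)\geq u\,m(u)-u^2m'(u)-\tfrac12m'(u)\,e .
\end{equation}
We apply this inequality twice.

First, take $m(u)=u/(|u|+\delta)$, for which $|m|\leq1$ and $m'=\delta/(|u|+\delta)^2$. Then
$$um-u^2m'=\frac{|u|^3}{(|u|+\delta)^2}\geq|u|-2\delta,$$
and \eqref{ebound} gives $m'e\leq\delta/2+3\delta^{-3}\mu$. As $\delta\leq\delta^{-3}\mu$, inequality \eqref{divm} yields
$$|u|\leq\diver(mV)+4\delta^{-3}\mu .$$
We integrate this against the cutoff between $B_{2R}$ and $B_{3R}$, whose gradient is at most $1/R\leq\delta$. The result is
\begin{equation}\label{L1}
\int_{B_{2R}}|u|\leq5\delta^{-3}\int_{B_{3R}}\mu .
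\end{equation}

Second, take
$$m(u)=u\left(1+\log\frac{1+\delta}{|u|+\delta}\right),$$
and put $\Lambda=1+\log(1+R)$. Since $|u|\leq1$ and $1/\delta\leq R$, we have $|m|\leq\Lambda|u|$ and $0\leq m'\leq\Lambda$. Moreover,
$$um-u^2m'=\frac{|u|^3}{|u|+\delta}\geq u^2-\delta|u| .$$
Now \eqref{divm} yields $u^2\leq\diver(mV)+\delta|u|+\Lambda e/2$. We integrate against the cutoff between $B_R$ and $B_{2R}$, and use \eqref{vsize}, \eqref{ebound} and \eqref{L1} in turn:
\begin{align*}
\int_{B_R}v^2\leq\int_{B_R}(u^2+e)&\leq2\Lambda\int_{B_{2R}}(\delta|u|+e)\\
&\leq6\Lambda\int_{B_{2R}}(\delta|u|+\delta^{-2}\mu)\leq36\Lambda\,\delta^{-2}\int_{B_{3R}}\mu .
\end{align*}
This is the desired estimate.
\end{proof}

Assume now that $\Sigma$ is stable and that $u\not\equiv0$. Let $w$ be any positive Jacobi function, and define on $\Sigma\setminus Z$
$$\cE=w^2\left|\nabla\frac vw\right|^2+\frac{\omega}{32}.$$

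\begin{lem}\label{lem:cacc}
The function $\cE$ is locally integrable on $\Sigma$. For every compactly supported Lipschitz function $\chi\geq0$,
\begin{equation}\label{cacc}
\int\cE\chi^2\leq2\int\chi\sqrt{\cE}\;v\,|\nabla\chi|,\qquad\text{and hence}\qquad\int\cE\chi^2\leq4\int v^2|\nabla\chi|^2 .
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\chi$ vanishes near $Z$. The quotient $f=v/w$ satisfies $\diver(w^2\nabla f)=wLv$. Multiplying by $f\chi^2$ and integrating by parts, we get
$$\int\big(w^2|\nabla f|^2+vLv\big)\chi^2=-2\int\chi\,v\,\langle w\nabla f,\nabla\chi\rangle .$$
Lemma \ref{lem:sub} gives the first inequality in \eqref{cacc}, and the second follows by Cauchy-Schwarz.

In general, the support of $\chi$ contains finitely many points of $Z$. Take logarithmic cutoffs $0\leq\chi_n\leq1$ that vanish near these points, tend to $1$ elsewhere, and satisfy $\int|\nabla\chi_n|^2\to0$. Since $v$ is locally bounded, the second inequality for $\chi\chi_n$ and Fatou's lemma show that $\cE\chi^2$ is integrable. We can then let $n\to\infty$ in the first inequality for $\chi\chi_n$.
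\end{proof}

Lemma \ref{lem:L2} bounds $v$ in terms of $\cE$, and Lemma \ref{lem:cacc} bounds $\cE$ in terms of $v$. Under \eqref{growth} the two bounds together force $\cE$ to vanish.

\begin{lem}\label{lem:liouville}
If $\Sigma$ has at most quartic area growth, then $\cE\equiv0$.
\end{lem}

\begin{proof}
Put $G(R)=\int_{B_R}\cE$ and let $R\geq2$. Below, $C$ and $c$ denote positive constants independent of $R$, $j$ and $n$.

We first show that $G$ grows at most polynomially. By \eqref{vsize} and \eqref{qomega}, $v^2\leq2+16\sqrt\cE$. Let $\zeta$ be the cutoff between $B_R$ and $B_{2R}$. The second inequality in \eqref{cacc} with $\chi=\zeta^2$ gives
$$\int\cE\zeta^4\leq16\int\big(2+16\sqrt\cE\big)\zeta^2\leq\frac12\int\cE\zeta^4+C\Area(B_{2R}).$$
Therefore
\begin{equation}\label{apriori}
G(R)\leq CR^4 .
\end{equation}

Next, the first inequality in \eqref{cacc} with $\chi=\zeta$ gives
$$G(R)^2\leq\frac{4}{R^2}\big(G(2R)-G(R)\big)\int_{B_{2R}}v^2 .$$
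Apply Lemma \ref{lem:L2} with radius $2R$ and $\delta=(1+G(6R))^{1/4}/R$. By \eqref{growth} and $\omega\leq32\,\cE$, the last integral is at most $CR^2\log R\,(1+G(6R))^{1/2}$. Hence
\begin{equation}\label{riccati}
G(R)^2\leq C\log R\;\big(G(6R)-G(R)\big)\big(1+G(6R)\big)^{1/2}.
\end{equation}

Suppose that $\cE\not\equiv0$. The sequence $a_j=G(6^j)$ is nondecreasing, and it is positive from some index $j_0\geq1$ on. So \eqref{riccati} implies
$$a_j^2\leq Cj\,(a_{j+1}-a_j)\,a_{j+1}^{1/2}\qquad\text{for all } j\geq j_0 .$$
Let $J$ be the set of indices $j\geq j_0$ such that $a_{j+1}\leq6^8a_j$. For $j\in J$,
$$a_j^{-1/2}-a_{j+1}^{-1/2}\geq\frac{a_{j+1}-a_j}{2a_{j+1}^{3/2}}\geq\frac{a_j^2}{2Cj\,a_{j+1}^2}\geq\frac cj .$$
The left-hand side is nonnegative for every $j\geq j_0$, and its sum over these indices is finite. Thus $\sum_{j\in J}1/j<\infty$.

On the other hand, $a_n\leq C\,6^{4n}$ by \eqref{apriori}. Hence at most $n/2+C$ of the indices $j_0\leq j<n$ lie outside $J$. So $J$ has positive lower density, and $\sum_{j\in J}1/j=\infty$. This is a contradiction.
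\end{proof}

We can now prove the general form of our result.

\begin{teo}\label{th:critical}
Let $\Sigma$ be a complete two-sided stable surface immersed in $\Ek$ with constant mean curvature $H$, where $4H^2+\kappa=0$. Assume that $\Sigma$ has at most quartic area growth. Then one of the following holds:
\begin{enumerate}[\rm (a)]
\item $u\equiv0$, and $\Sigma$ is a vertical cylinder over a complete curve of geodesic curvature $2H$.
\item $\Sigma$ is an entire vertical graph, the metric $u^2g$ is complete, and every positive Jacobi function on $\Sigma$ is a constant multiple of $u$.
\end{enumerate}
\end{teo}

\begin{proof}
If $u\equiv0$, then $\Sigma$ covers a vertical cylinder over a complete curve of geodesic curvature $2H$. This curve is a straight line or a horocycle, so the cylinder is simply connected and (a) holds.

Assume $u\not\equiv0$, and let $w$ be any positive Jacobi function. By Lemma \ref{lem:liouville}, $\omega\equiv0$ and $v/w$ is constant on the connected set $\Sigma\setminus Z$. The first fact means that $q\leq u^2$, so that $v=|u|$. The second then gives $|u|=cw$ on $\Sigma$, with $c>0$. In particular $u$ has no zeros, and $w$ is a multiple of $u$.

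Now \eqref{bounds} gives $|\nabla u|\leq u^2$, that is, $1/|u|$ is $1$-Lipschitz. Along any curve parametrized by arc length $s\geq0$ we thus have $|u|\geq1/(C+s)$. Hence $u^2g$ is complete.

We finish as in \cite[Section 3]{FeMi2}. Every tangent vector $Y$ satisfies
$$|d\pi(Y)|^2=|Y|^2-\langle Y,\xi\rangle^2\geq u^2|Y|^2 .$$
So the pullback by $\pi$ of the metric of $\Mk$ is a complete Riemannian metric on $\Sigma$. It follows that $\pi:\Sigma\to\Mk$ is a covering map, and hence a diffeomorphism.
\end{proof}

It remains to relate stability and area growth to minimization in $\Nil$. We use the boxes
$$D_R=\{|x_1|\leq R,\ |x_2|\leq R,\ |x_3|\leq R^2\},\qquad R\geq2 .$$
Along a unit speed curve starting at the origin one has $|x_3'(s)|\leq1+s/2$. So $D_R$ contains the ambient ball of radius $R$ centered at the origin. The volume of $D_R$ is $8R^4$. Each vertical face has area $4R^3$, and the area element of the other two faces is $(1+(x_1^2+x_2^2)/4)^{1/2}dx_1dx_2$. Hence $\Area(\partial D_R)\leq CR^3$.

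\begin{proof}[Proof of Theorem \ref{th:main}]
The implication (i) $\Rightarrow$ (iii) is Theorem \ref{th:critical} in $\Nil$.

Assume (iii). Then $\Nil$ is foliated by minimal surfaces, namely the vertical planes parallel to $\Sigma$ or the vertical translates of $\Sigma$. The unit normal of the foliation is divergence free. By the divergence theorem, each side of $\Sigma$ minimizes perimeter in bounded open sets. This is (ii).

Assume (ii), and let $E$ be the region bounded by $\Sigma$. Clearly $\Sigma$ is stable. We may suppose that it passes through the origin. Comparing $E$ with $E\setminus D_R$, we obtain
$$\Area(B_R)\leq\Area(\Sigma\cap D_R)\leq\Area(\partial D_R)\leq CR^3 .$$
(For vertical graphs this bound is in \cite{MaNe}.) Thus (i) holds.

The last assertion of the theorem follows from the classification of entire minimal graphs in \cite{FeMi2}, recalled at the beginning of the introduction.
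\end{proof}

\section{Horizontal graphs and further results}\label{sec:further}

Our first application concerns graphs along the horizontal translations
$$(x_1,x_2,x_3)\longmapsto(x_1+t,\ x_2,\ x_3+tx_2/2).$$
In the coordinates $(x,y,s)=(x_1,x_2,x_3-x_1x_2/2)$, the metric of $\Nil$ is $dx^2+dy^2+(ds+y\,dx)^2$, and these translations are generated by $\partial_x$. An \emph{entire horizontal graph} is a surface $x=\varphi(y,s)$ with $\varphi$ defined on $\R^2$. Its area element is $W\,dy\,ds$, where
$$W=\sqrt{(1+y\varphi_s)^2+\varphi_y^2+\varphi_s^2}\,.$$
So the graph is minimal if and only if
\begin{equation}\label{horiz}
\left(\frac{\varphi_y}{W}\right)_y+\left(\frac{y+(1+y^2)\varphi_s}{W}\right)_s=0 .
\end{equation}
In contrast with the vertical case, this equation has few entire solutions.

\begin{teo}\label{th:horiz}
The $C^2$ solutions of \eqref{horiz} on $\R^2$ are exactly the functions
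$$\varphi(y,s)=as+b\int_0^y\sqrt{(1+ar)^2+a^2}\;dr+c,\qquad a,b,c\in\R .$$
Thus an entire horizontal minimal graph in $\Nil$ is a vertical plane (if $a=0$) or a translate of one of the saddle-type graphs of {\rm \cite{FMP}} (if $a\neq0$).
\end{teo}

\begin{proof}
A $C^2$ solution is smooth, and its graph $\Sigma$ is properly embedded, hence complete. The horizontal translates of $\Sigma$ form a minimal foliation of $\Nil$. As in the proof of Theorem \ref{th:main}, $\Sigma$ is then area-minimizing, so it is stable and has at most cubic area growth.

In the orthonormal frame $\{\partial_x-y\partial_s,\ \partial_y,\ \partial_s=\xi\}$, the unit normal of $\Sigma$ is $\eta=(1+y\varphi_s,-\varphi_y,-\varphi_s)/W$. Therefore
$$u=-\varphi_s/W,\qquad\langle\eta,\partial_x\rangle=1/W .$$
The second function is a positive Jacobi function. In both cases of Theorem \ref{th:critical}, $u$ is a constant multiple of it. So $\varphi_s$ is a constant $a$, and $\varphi=as+\psi(y)$.

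For such functions, \eqref{horiz} says that $\psi'/W$ is constant. This is equivalent to $\psi'=b\sqrt{(1+ay)^2+a^2}$ for some $b\in\R$, which proves the formula. If $a\neq0$, the isometry $(x_1,x_2,x_3)\mapsto(x_1,x_2+1/a,x_3-x_1/(2a))$ takes $\Sigma$ to a graph of the form
$$x_3=\frac{x_1x_2}{2}+b'\int_0^{x_2}\sqrt{1+r^2}\,dr+c' ,$$
which is a saddle-type graph up to a vertical translation.
\end{proof}

For the second application we recall the two half-space theorems of $\Nil$. A properly immersed minimal surface lying on one side of a vertical plane is a parallel vertical plane \cite{DaHa}. A properly immersed minimal surface lying on one side of an entire minimal vertical graph is a vertical translate of that graph \cite{DMR1}. Following the strategy of Hoffman and Meeks \cite{HoMe}, we combine them with the construction of a stable surface between two given ones.

\begin{teo}\label{th:dist}
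Let $\Sigma_1,\Sigma_2$ be properly embedded minimal surfaces in $\Nil$ at distance $d>0$ from each other. Then they are parallel vertical planes.
\end{teo}

\begin{proof}
Let $C_1$ be the closure of the component of $\Nil\setminus\Sigma_1$ that does not contain $\Sigma_2$, and define $C_2$ symmetrically. The distance between $C_1$ and $C_2$ is $d$. Call a set $E$ \emph{admissible} if $C_1\subset E\subset\Nil\setminus C_2$ up to null sets, and write $P$ for the perimeter.

Let $E_n$ minimize perimeter in $D_{n+1}$ among the admissible sets that coincide with $C_1$ outside $D_n$. Fix a radius $r_0<d/3$ smaller than the injectivity radius of $\Nil$. An ambient ball $B$ of radius $r_0$ misses $C_1$ or $C_2$, so $E_n\setminus B$ or $E_n\cup B$ is admissible. Hence $P(E_n;B)\leq\Area(\partial B)$ whenever $B\subset D_n$. By the usual compactness theorem, a subsequence converges to an admissible set $E$ that minimizes perimeter among its compactly supported admissible perturbations and satisfies the same bound. Since $D_R$ can be covered by $CR^4$ balls of radius $r_0$, we get
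\begin{equation}\label{perE}
P(E;D_R)\leq CR^4 .
\end{equation}

We claim that, in a small ball around any point, $E$ minimizes perimeter without constraint. This only needs to be checked at points of $\Sigma_1\cup\Sigma_2$, and by symmetry at points of $\Sigma_1$. As $\Sigma_1$ is a smooth minimal surface, such a point is the center of a ball $B$, disjoint from $C_2$, in which $C_1$ minimizes perimeter. If $E'$ coincides with $E$ outside a compact subset of $B$, then
\begin{align*}
P(E';B)+P(C_1;B)&\geq P(E'\cup C_1;B)+P(E'\cap C_1;B)\\
&\geq P(E;B)+P(C_1;B).
\end{align*}
This proves the claim. By the regularity theory of perimeter minimizers, $\partial E$ is a nonempty, smooth, properly embedded minimal surface.

Let $M$ be a component of $\partial E$. By the maximum principle, $M$ is disjoint from $\Sigma_1\cup\Sigma_2$ or equal to one of these surfaces. In either case, small compactly supported normal variations of $M$ towards a suitable side are admissible. The second variation takes the same value on $f$ and on $|f|$, so $M$ is stable. By \eqref{perE} and Theorem \ref{th:main}, $M$ is a vertical plane or an entire vertical graph. Each $\Sigma_i$ lies on one side of $M$. The half-space theorems then show that $\Sigma_1,\Sigma_2$ are parallel vertical planes or vertical translates of an entire graph.

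It remains to exclude the second possibility. Say that $\Sigma_1$ is $x_3=f$ and $\Sigma_2$ is $x_3=f+c$, with $c>0$. Then consecutive graphs of the sequence $x_3=f+nc$ are at distance $d$. Consider the horizontal lift, starting on $\Sigma_1$, of a positively oriented circle of radius $R$ in $\R^2$. It has length $2\pi R$, and $x_3-f$ goes from $0$ to $\pi R^2$ along it. Hence $2\pi R\geq d\,\lfloor\pi R^2/c\rfloor$, which is false for large $R$.
\end{proof}

Theorem \ref{th:critical} also gives a counterpart of Theorem \ref{th:main} in $\H^2\times\R$.

\begin{cor}
A complete $H=1/2$ surface in $\H^2\times\R$ is stable and has at most quartic area growth if and only if it is a vertical cylinder over a horocycle or an entire vertical graph.
\end{cor}

\begin{proof}
One implication is Theorem \ref{th:critical}. Conversely, a cylinder over a horocycle is isometric to $\R^2$ and has $L=\Delta$. An entire graph is stable, because $u$ has no zeros. Its sister surface in $\Nil$ is complete and transverse to the fibers, so it is an entire graph by \cite{DaHa}. The two surfaces are isometric, and the area bound follows from Theorem \ref{th:main}.
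\end{proof}

We close with the questions that are left open. Theorem \ref{th:main} shows a gap in the area growth of complete two-sided stable minimal surfaces in $\Nil$: if it is at most quartic, then it is at most cubic. So the conjecture stated in the introduction is equivalent to the assertion that stability alone implies \eqref{growth}, and we do not know how to prove this. The growth hypothesis was used only in Lemma \ref{lem:liouville}, and the earlier lemmas are available without it. Similarly, the strong half-space conjecture of \cite{DMR1} concerns arbitrary disjoint properly immersed minimal surfaces, whereas Theorem \ref{th:dist} treats embedded ones at positive distance. When the distance is zero, our construction gives no area bound for the intermediate stable surface.

\end{document}
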